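\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\too}{\longrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\od}{\mathrm{ord}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Pic}{Pic}
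\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\newtheorem{Lem}{Lemma}
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}
\newtheorem{Cor}[Lem]{Corollary}

\title[Line bundles and refined exceptional zeros]{Line bundles on modular curves and refined exceptional zero conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Mazur and Tate conjectured a formula for the leading term of the modular element of an elliptic curve in terms of its Tate periods.
Bullach and Honnor recently established its $\ell$-part for primes $\ell\geq 5$ with large Galois image.
We map the universal extension of the Steinberg representation to the torsion cohomology of modular curves by means of explicit line bundles.
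This yields the conjecture for every semistable elliptic curve over $\Q$, the primes $2$ and $3$ included, once the order of the rational torsion subgroup is inverted and, for layers with several prime factors, also the Tamagawa numbers.
It also proves, for curves of non-square discriminant, Darmon's conjecture that his $p$-adic periods are powers of the Tate period.
\end{abstract}
\maketitle

\tableofcontents

\subsection*{Introduction}
Let $E$ be an elliptic curve over $\Q$ of conductor $N$, with newform $f$, N\'eron differential $\omega_E$, period lattice $\Lambda_E$ and real period $\Omega=\int_{E(\R)}|\omega_E|$.
For $x\in\Q$ put $\{x\}=2\pi i\int_{i\infty}^{x}f(z)\,dz$.
In \cite{MT} Mazur and Tate introduced the modular elements
$$\theta_M=\sum_{a\in(\Z/M\Z)^\times}\frac{\re\{a/M\}}{\Omega}\,[a]\ \in\ \Q[G_M],\qquad G_M=(\Z/M\Z)^\times/\{\pm1\}.$$
In particular, $\theta_1=L(E,1)/\Omega$.
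Suppose that $M>2$ and that $E$ has split multiplicative reduction at every member of the set $S$ of prime divisors of $M$.
Put $r=|S|$.
For $p\in S$ let $q_p$ be the Tate period, $c_p=\ord_p(q_p)$ the Tamagawa number and $\rec_p\colon\Q_p^\times\to G_M$ the reciprocity map.
The leading term conjecture of Mazur and Tate (\cite{MT}, Conjecture 6; we follow the formulation in \cite{BH}) predicts that
\begin{equation}\label{conj}
\theta_M\equiv\frac{\theta_1}{\prod_{p\in S}c_p}\ \prod_{p\in S}\bigl([\rec_p(q_p)]-1\bigr)\quad\bmod I^{r+1}.
\end{equation}
Here $I$ is the augmentation ideal of $R[G_M]$ for a subring $R\subseteq\Q$.
Computations of Llerena-C\'ordova show that this can fail, even for semistable curves and prime $M$, unless $|E(\Q)_\tors|$ is invertible in $R$ (see \cite{Ll}).

The conjecture can be studied one prime $\ell$ at a time.
If $M$ is a power of $\ell\geq5$, its $\ell$-part follows from the exceptional zero formula of Greenberg and Stevens (cf.~\cite{GS}).
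For prime conductor, de Shalit treated the tame part at primes $\ell\geq5$ not dividing the modular degree (cf.~\cite{dS}), and Lecouturier extended this work to Eisenstein primes $\ell\geq 5$ (cf.~\cite{Le}).
The best result so far is due to Bullach and Honnor (cf.~\cite{BH}).
Using Kato's Euler system, they prove the $\ell$-part of \eqref{conj}, along with several other predictions of \cite{MT}, when $\ell\geq5$, the $\ell$-adic Galois image contains $\SL_2(\Z_\ell)$ and a local condition at $\ell$ holds.
For semistable curves this covers all $\ell\geq11$.

The aim of this note is to reach the primes $2$ and $3$ and primes of small Galois image.
We prove that \emph{the congruence \eqref{conj} holds for every semistable $E$, provided that $|E(\Q)_\tors|$ and, in case $r>1$, the numbers $c_p$ are invertible in $R$} (see Corollary \ref{semistable}).
For $r=1$ this is the corrected conjecture of \cite{Ll} for semistable curves in full, including the primes that divide $c_p$.
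For arbitrary $E$ we obtain the $\ell$-part, under the same condition on Tamagawa numbers, whenever $E[\ell]$ is absolutely irreducible and $\ell$ does not divide the Manin constant (see Theorem \ref{MT}).
The cases that we leave open are listed in Remark \ref{open}.

A second application concerns the periods $I_\Psi\in\Q_p^\times$ that Darmon attached to $E$ in \cite{Da}.
He showed that they are rational powers of $q_p$ up to roots of unity.
He conjectured that they lie in $q_p^{\Z}$ when $E$ is alone in its isogeny class (\cite{Da}, Conjecture 3).
Barrera Salazar and Llerena-C\'ordova recently obtained part of the missing root of unity for curves of prime conductor (cf.~\cite{BL}).
We prove Darmon's conjecture whenever the discriminant of $E$ is not a square (see Theorem \ref{Darmon}).

Let us describe the method.
In Section \ref{one} we recall the universal extension
$$0\too\St\otimes\,\Q_p^\times/(1+p^k\Z_p)\too\cE\too\Z\too0$$
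of the Steinberg representation of $\GL_2(\Q_p)$ (cf.~\cite{BG2}, \cite{Ge}), and express the leading term of $\theta_M$ through it.
This step follows Dasgupta--Spie\ss\ \cite{DS} and Bergunde--Gehrmann \cite{BG1}, \cite{BG2}.

Section \ref{two} contains the new construction.
An element of $\cE$ determines a trivialization modulo $p^k$ of a power of the Hodge bundle over the ordinary locus of a modular curve.
A modular parametrization determines an integer for each supersingular point.
Over the tube of each supersingular point we raise the line bundle to this integer, and we glue the results using the trivialization.
This maps $\cE$ equivariantly to the Picard groups of the modular tower, taken modulo $p^k$, and the Tate period lies in the kernel for an obvious reason.
A homomorphism going back to Tate converts these line bundles into torsion classes in \'etale cohomology (see Theorem \ref{mainthm}).
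With $p$-adic Banach coefficients, the appearance of such extensions in completed cohomology is a theorem of Breuil (cf.~\cite{Br}).

In Section \ref{three} we move these classes around by the absolute Galois group of $\Q$ and evaluate them on modular symbols.
The proofs use no deformation of $f$ and no Euler system, and they do not rely on the theorem of Greenberg and Stevens.

\subsection*{Notation}
We write $C(X,A)$ for the locally constant functions from $X$ to an abelian group $A$, and $C_c(X,A)$ for those of compact support.
Unadorned tensor products are over $\Z$.
The $\ell$-primary component of a torsion group $A$, or of an element $a\in A$, is denoted by $A_\ell$, respectively $a_\ell$.
We fix embeddings of $\overline{\Q}$ into $\C$ and into each $\C_p$, and put $\cG_\Q=\operatorname{Gal}(\overline{\Q}/\Q)$.
The valuation ring of $\C_p$ is denoted by $O$.

\section{Extensions of the Steinberg representation}\label{one}
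We attach a period to every invariant distribution on a product of $p$-adic lines and show that it computes a leading term in a group ring.
The results of this section are variants of known ones. We give proofs in order to fix all signs.

\subsection{The universal extension}
Fix a prime $p$ and an integer $k\geq1$, and put $D_p=\Q_p^\times/(1+p^k\Z_p)$.
The Steinberg representation of $\GL_2(\Q_p)$ is
$$\St_p=C(\PP^1(\Q_p),\Z)/\Z.$$
Identifying $x\in\Q_p$ with the line through $(x,1)$, and normalizing functions to vanish at $\infty$, we have $\St_p=C_c(\Q_p,\Z)$.
This module is generated over $\Z[\GL_2(\Q_p)]$ by the characteristic function $1_{\Z_p}$.

Consider the pairs $(\Phi,n)$, where $n\in\Z$ and $\Phi\colon\Q_p^2\setminus\{0\}\to D_p$ is locally constant with
$$\Phi(ty)=t^n\Phi(y)\quad\mbox{for all }t\in\Q_p^\times.$$
Let $\cE_p$ be the group of these pairs modulo the pairs $(\Phi,0)$ with constant $\Phi$.
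The group $\GL_2(\Q_p)$ acts by $(g\Phi)(y)=\Phi(g^{-1}y)$.
There is an exact sequence
$$0\too\St_p\otimes D_p\too\cE_p\too\Z\too0,$$
in which $v\otimes a$ is sent to $(a^v,0)$.
This is the universal extension of \cite{BG2}, Section 6.1, and \cite{Ge}, Section 1, reduced modulo $1+p^k\Z_p$.
We denote its class by
$$z_p\in\HH^1(\GL_2(\Q_p),\St_p\otimes D_p).$$

Let $t\in\Q_p^\times$ act through $\diag(t,1)$.
Define $\Phi_0(y_1,y_2)$ to be $y_1$ if $|y_1|>|y_2|$ and $y_2$ otherwise, and put $e(x)=\Phi_0(x,1)$.
Using the lift $(\Phi_0,1)$ of $1\in\Z$ we find that the restriction of $z_p$ to $\Q_p^\times$ is represented by the cocycle
\begin{equation}\label{cocycle}
z_p(t)(x)=t\cdot e(x/t)/e(x).
\end{equation}

We will often use the following immediate consequence of the definition of $z_p$.

\begin{Lem}\label{vanish}
Let $\Gamma$ be a subgroup of $\GL_2(\Q_p)$, let $W$ be a $\Gamma$-module and let $A$ be an abelian group.
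Suppose that a homomorphism $\St_p\otimes D_p\otimes W\to A$ extends to a $\Gamma$-invariant homomorphism $\cE_p\otimes W\to A$.
Then the image of $z_p$ in $\HH^1(\Gamma,\Hom(W,A))$ vanishes.
\end{Lem}

\subsection{Periods}
Let $S=\{p_1,\ldots,p_r\}$ be a non-empty set of primes and $U\subseteq\Q^\times$ the free abelian group generated by $S$.
We put
$$\Q_S=\prod_{p\in S}\Q_p,\qquad\Z_S=\prod_{p\in S}\Z_p,\qquad\St_S=\bigotimes_{p\in S}\St_p=C_c(\Q_S,\Z).$$
By the K\"unneth formula there is a generator $\vartheta$ of $\HH_r(U,\Z)$ with the following property.
If $b_i$ is a $1$-cocycle of $p_i^\Z$ with values in a module $N_i$, then
\begin{equation}\label{kunneth}
(b_1\times\cdots\times b_r)\cap\vartheta=[\,b_1(p_1)\otimes\cdots\otimes b_r(p_r)\,]\quad\mbox{in }\HH_0(U,N_1\otimes\cdots\otimes N_r).
\end{equation}
Let $\ell$ be a prime and $\mu\colon\St_S\to\Z_\ell$ a $U$-invariant homomorphism.
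We write $\mu(B)$ for $\mu(1_B)$.
The period of $\mu$ is
$$\per(\mu)=\mu\bigl((z_{p_1}\cup\cdots\cup z_{p_r})\cap\vartheta\bigr)\ \in\ \Z_\ell\otimes D_{p_1}\otimes\cdots\otimes D_{p_r}.$$
These elements are compatible as $k$ varies.

\subsection{Leading terms}
Let $M=\prod_{p\in S}p^{e_p}$ with $1\leq e_p\leq k$.
We normalize the reciprocity map $\rec_p\colon D_p\to G_M$ as follows: for $u\in\Z_p^\times$ the element $\rec_p(p^nu)$ is the class of an integer that is congruent to $u$ modulo $p^{e_p}$ and to $p^{-n}$ modulo $M/p^{e_p}$.
The product $\prod_p\rec_p$ is trivial on $U$.
Let $I$ be the augmentation ideal of $\Z_\ell[G_M]$.
The rule $\otimes_p\,a_p\mapsto\prod_p([\rec_p(a_p)]-1)$ defines a $\Z_\ell$-linear map
$$\rec_S\colon\Z_\ell\otimes D_{p_1}\otimes\cdots\otimes D_{p_r}\too I^r/I^{r+1}.$$

\begin{Pro}\label{leading}
\begin{enumerate}[(a)]
\item We have $(\ord_{p_1}\otimes\cdots\otimes\ord_{p_r})(\per(\mu))=\mu(\Z_S)$.
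\item The element
$$\Theta(\mu)=\sum_{a\in(\Z/M\Z)^\times}\mu(a+M\Z_S)\,[a]$$
lies in $I^r$, and its class modulo $I^{r+1}$ is $\rec_S(\per(\mu))$.
\end{enumerate}
\end{Pro}
\begin{proof}
By \eqref{cocycle} the cocycle $\ord_p\circ z_p$ takes values in $\Z_p^\times$-invariant functions, factors through $\Q_p^\times/\Z_p^\times$ and sends $p$ to $1_{p\Z_p}$.
Hence (a) follows from \eqref{kunneth} and the $U$-invariance of $\mu$.

For (b) let $t\in\Q_p^\times$ act on functions $F\colon\Q_p\to\Z_\ell[G_M]$ by
$$(t\ast F)(x)=[\rec_p(t)]\,F(x/t).$$
Consider the locally constant functions
$$F_1(x)=[\rec_p(x)]\cdot1_{|x|\geq1}\qquad\mbox{and}\qquad F_2(x)=[\rec_p(e(x))].$$
Both agree with $[\rec_p(x)]$ for large $x$.
Therefore $t\ast F_1-F_1$ and $t\ast F_2-F_2$ are cohomologous cocycles with values in $C_c(\Q_p,\Z_\ell[G_M])$.
Let $b_p$ be their common class.
Since $\prod_p\rec_p$ is trivial on $U$, multiplication of functions gives a class
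$$b_{p_1}\cup\cdots\cup b_{p_r}\in\HH^r(U,C_c(\Q_S,\Z_\ell[G_M]))$$
for the untwisted action.
We cap it with $\vartheta$, apply $\mu$ and compute the result in two ways.

The first cocycle is $[\rec_p(x)]$ times an integer-valued cocycle that factors through $\Q_p^\times/\Z_p^\times$, has $\Z_p^\times$-invariant values and sends $p$ to $1_{p\Z_p^\times}$.
By \eqref{kunneth} the result is the integral of $\prod_p[\rec_p(x_p)]$ over $\prod_p p\Z_p^\times$.
By $U$-invariance this is the integral over $\Z_S^\times$, which is $\Theta(\mu)$.

The second cocycle takes values in $C_c(\Q_p,I)$.
By \eqref{cocycle} it is congruent to $[\rec_p(z_p(t))]-1$ modulo $I^2$.
Thus the result lies in $I^r$ and is congruent to $\rec_S(\per(\mu))$ modulo $I^{r+1}$.
\end{proof}

\section{Line bundles on modular curves}\label{two}
In this section $p$ is a prime of split multiplicative reduction of $E$.
We drop the index $p$ from $\St_p$, $D_p$, $\cE_p$, $q_p$ and $c_p$.
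Our goal is to map $\cE$ to the cohomology of modular curves with coefficients in the torsion group
$$A_k=O^\times/(1+p^kO).$$

\subsection{Tate's homomorphism}\label{Tate}
The following construction is a form of the pairing of \cite{Ta}, Section 4. For abelian varieties with good reduction see also \cite{DW}.

Let $X$ be a smooth projective curve over $\overline{\Q}_p$, not necessarily connected, and let $\cC$ be a finite set of points meeting every component.
A line bundle is \emph{rigidified} if it is equipped with a trivialization over $\cC$.
Let $J=\Pic^0(X,\cC)$ be the generalized Jacobian of rigidified line bundles of degree zero on each component.
Kummer theory gives $J[m]=\HH^1_c(X\setminus\cC,\mu_m)$.

Choose a semistable model of $X$, defined over a finite extension of $\Q_p$, in which $\cC$ extends to disjoint sections of the smooth locus.
The rigidified line bundles on this model that have degree zero on every irreducible component of each fibre form a semi-abelian scheme $\cJ$ with generic fibre $J$ (see \cite{BLR}, Chapters 8 and 9).
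Homomorphisms between generic fibres of semi-abelian schemes over a normal noetherian base extend uniquely (\cite{FC}, Proposition I.2.7).
So $\cJ$ does not depend on the model and is functorial in the pair $(X,\cC)$.

Let $J^b\subseteq J(\C_p)$ be the group of points that have a non-zero multiple in $\cJ(O)$.
As $\cJ(O)$ is divisible, we have $J^b=\cJ(O)+J_\tors$.

\begin{Lem}\label{alpha}
There is a homomorphism
$$\alpha_k\colon J^b\too\HH^1_c(X\setminus\cC,A_k)$$
that commutes with pullback along morphisms of pairs and vanishes on the kernel of $\cJ(O)\to\cJ(O/p^k)$.
It maps the kernel of $\cJ(O)\to\cJ(\overline{\F}_p)$ to elements of $p$-power order.
\end{Lem}
\begin{proof}
Let $\chi\colon J_\tors\to\mu_\infty(\C_p)$ be a character.
For $m\geq1$ let $\cJ[m]^{\mathrm f}$ be the finite part of $\cJ[m]$ over $O$.
It is a finite flat group scheme that contains all points of $\cJ[m]$ with values in $O$ or $O/p^k$.
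Since its Cartier dual is finite over $O$, the restriction of $\chi$ to its generic fibre extends uniquely to a homomorphism $\cJ[m]^{\mathrm f}\to\Gm$.
By uniqueness these homomorphisms are compatible as $m$ varies.
The ring $O/p^k$ is a union of finite rings, so $\cJ(O/p^k)$ is a torsion group.
We therefore obtain a homomorphism
$$\cJ(O)\too\cJ(O/p^k)\too(O/p^k)^\times=A_k.$$
On the torsion points of $\cJ(O)$ it agrees with the reduction of $\chi$.
Hence the two maps combine to a homomorphism $\tilde\chi\colon J^b\to A_k$.

For $x\in J^b$ we define $\alpha_k(x)$ to be the map $\chi\mapsto\tilde\chi(x)$.
It is an element of
$$\Hom_{\mathrm{cont}}\bigl(\Hom(J_\tors,\mu_\infty),A_k\bigr)=\HH^1_c(X\setminus\cC,A_k).$$
Functoriality and the vanishing are clear from the construction.
The last claim holds because the kernel of $\cJ(O/p^k)\to\cJ(\overline{\F}_p)$ is $p$-primary.
\end{proof}

Let us apply this to the pair $(E,\{0\})$.
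The Tate uniformization $\Gm\to E$ is a $\Z$-torsor $\tau$ on the rigid analytic curve $E$, trivialized at the origin.
For $a\in\C_p^\times$ let $\cL_a$ be the line bundle obtained by pushing out $\tau$ along $1\mapsto a$.
The map $a\mapsto\cL_a$ is a Tate uniformization of $\Pic^0(E)$.
Its kernel is $q^\Z$, and it identifies the $p$-adic completions of $\Gm$ and $\cJ$.
In particular, every $\cL_a$ lies in $J^b$.

\begin{Lem}\label{tatecurve}
\begin{enumerate}[(a)]
\item There is a class $\hat\tau\in\HH^1(E,\widehat{\Z})$, not divisible by any prime, such that $\alpha_k(\cL_a)=\hat\tau\otimes a$ for all $a\in O^\times$.
\item If $a\in\Q_p^\times$ satisfies $\alpha_k(\cL_a)=0$ for all $k$, then $a\in q^\Z$.
\end{enumerate}
\end{Lem}
\begin{proof}
A character $\chi$ restricts to the subgroup $\mu_\infty\subseteq J_\tors$ as the $d$-th power map for some $d\in\widehat{\Z}$.
Then $\tilde\chi(\cL_a)=a^d$ for $a\in O^\times$.
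The map $\chi\mapsto d$ is onto $\widehat{\Z}$ and defines $\hat\tau$.

For (b) write $\cL_a=\cL_u+t$ with $u\in O^\times$ and $t\in J_\tors$.
Choose $\chi$ with kernel $\mu_\infty$.
Then $\chi(t)=\tilde\chi(\cL_a)$ is trivial in $A_k$ for all $k$, so $t\in\mu_\infty$.
We may therefore assume that $t=0$, and then (a) gives $u=1$.
\end{proof}

\subsection{Modular parametrizations}
For a compact open subgroup $K\subseteq\GL_2(\A_f)$ let $Y_K$ be the modular curve over $\Q$ that classifies elliptic curves $B$ up to isogeny, together with a $K$-orbit of isomorphisms between $\A_f^2$ and the adelic Tate module of $B$.
Let $X_K$ be its compactification and $\cC_K$ the set of cusps.
The group $\GL_2(\A_f)$ acts on this tower from the right by morphisms defined over $\Q$.
For a torsion group $A$ with trivial Galois action we put
$$\Pi(A)=\varinjlim_K\HH^1_c(Y_{K,\overline{\Q}},A).$$
This is an exact functor of $A$, and it carries commuting actions of $\GL_2(\A_f)$ and $\cG_\Q$.
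We also put
$$\cP=\varinjlim_K\ \{\pi\colon X_K\to E\mbox{ defined over }\Q\mid\pi(\cC_K)=0\}.$$
The map $\pi\mapsto\pi^\ast\omega_E$ embeds the $\GL_2(\A_f)$-module $\cP$ into the space of adelic cusp forms of weight two.
Each $\pi\in\cP$ induces a Galois equivariant map $\pi^\ast\colon\HH^1(E_{\overline{\Q}},A)\to\Pi(A)$, which is additive in $\pi$.
Finally, we consider the $\GL_2(\A_f^p)$-module
$$\cP_p=\Hom_{\GL_2(\Q_p)}(\St,\cP).$$
Since $\St$ is generated by one element, each $\psi\in\cP_p$ is fixed by an open subgroup of $\GL_2(\A_f^p)$.

\subsection{Twisting at supersingular points}
Let $K^p\subseteq\GL_2(\A_f^p)$ be a principal congruence subgroup of level at least $3$.
For the remainder of Section \ref{two} all curves are regarded as rigid analytic curves over $\C_p$.
Let $\cX$ be the smooth model over $O$ of the curve of level $\GL_2(\Z_p)K^p$.
Denote its special fibre by $\overline{\cX}$ and the set of supersingular points of $\overline{\cX}$ by $\Sigma$.

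Let $K=K_pK^p$ with $K_p\subseteq\GL_2(\Z_p)$.
The ordinary locus $X_K^\od$ is the affinoid of all points that do not specialize to $\Sigma$.
It contains the cusps.
We regard a function $\eps\colon\Sigma\to\Z$ as a function on the complement of $X_K^\od$.
The sets
$$V_m=X_K^\od\cup\eps^{-1}(m),\qquad m\in\eps(\Sigma),$$
are tubes of open subsets of $\overline{\cX}$.
They form an admissible covering of $X_K$, and any two of them meet in $X_K^\od$.

Let $L$ be a line bundle on $X_K$ with a trivialization $s$ over $X_K^\od$.
We define
$$(L,s)^{[\eps]}$$
by gluing the line bundles $L^{\otimes m}|_{V_m}$ so that the sections $s^{\otimes m}$ correspond to each other.
The result is trivialized over $X_K^\od$.
In particular it is rigidified at the cusps, and by GAGA it defines an element of $\Pic(X_K,\cC_K)$.
This operation is additive both in $(L,s)$ and in $\eps$, and it commutes with pullback.
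The same definition applies to $\Z$-torsors.
It also applies to line bundles on a formal model of $X_K$ lying over $\cX$, or on a reduction of such a model, with a trivialization over the preimage of $\overline{\cX}\setminus\Sigma$.

A non-cuspidal ordinary point of the full tower is given by an elliptic curve $B$ over $\C_p$ with ordinary or multiplicative reduction.
The rational Tate module of its formal group $\widehat{B}$ is a line
$$\mathbf{l}\subseteq V_pB=\Q_p^2.$$
For $v\in C(\PP^1(\Q_p),\Z)$ and small $K_p$ we get a locally constant function $v(\mathbf{l})$ on $X_K^\od$.
We view it as a trivialization of the trivial $\Z$-torsor.
The map $v\mapsto v(\mathbf{l})$ is $\GL_2(\Q_p)$-equivariant.

\begin{Pro}\label{weight}
Let $\psi\in\cP_p$ be fixed by $K^p$.
There is a unique function $\eps=\eps_\psi\colon\Sigma\to\Z$ such that
\begin{equation}\label{torsor}
\psi(v)^\ast\tau\cong(\Z,v(\mathbf{l}))^{[\eps]}\quad\mbox{for all }v\in\St
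\end{equation}
as $\Z$-torsors rigidified at the cusps, at all sufficiently small levels.
Moreover:
\begin{enumerate}[(a)]
\item As a function on the supersingular locus of the tower, $\eps_\psi$ is $\GL_2(\Q_p)$-invariant. The map $\psi\mapsto\eps_\psi$ is additive and $\GL_2(\A_f^p)$-equivariant.
\item The divisor $c\sum_{x\in\Sigma}\eps(x)\,x$ on $\overline{\cX}$ is the divisor of a rational function that takes the value $1$ at every cusp.
\end{enumerate}
\end{Pro}
\begin{proof}
Put $v_0=1_{\Z_p}$ and $\pi=\psi(v_0)$.
The map $\pi$ is defined on $X_0=X_{K_0(p)K^p}$.
By \cite{DR} this curve has a semistable model whose special fibre consists of two copies of $\overline{\cX}$ that cross at the supersingular points.
The tube of each $x\in\Sigma$ is an annulus $|p|<|t|<1$.
The ordinary locus is a disjoint union $W_0\sqcup W_1$, where $v_0(\mathbf{l})$ equals $i$ on $W_i$.
Here $W_0$ is the locus on which the level structure is the canonical subgroup, and it maps isomorphically onto the ordinary locus of level $\GL_2(\Z_p)K^p$.
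Every connected component of $W_0\sqcup W_1$ is an affinoid with smooth irreducible reduction and contains a cusp.

Recall that $\Z$-torsors on a semistable curve come from its dual graph.
Thus a $\Z$-torsor on $X_0$ with a trivialization over $W_0\sqcup W_1$ is classified by its jumps.
The jump at $x\in\Sigma$ is the difference between the given section on $W_1$ and the continuation, across the annulus at $x$, of the given section on $W_0$.
The pair $(\Z,v_0(\mathbf{l}))$ has jump $1$ everywhere.
Hence $(\Z,v_0(\mathbf{l}))^{[\eps]}$ has jump $\eps(x)$ at $x$.

On each component of the ordinary locus, $\pi$ lifts to a map $\tilde\pi$ to $\Gm$, which we normalize to be $1$ at one cusp.
A unit on an affinoid with irreducible reduction has constant absolute value, so $|\tilde\pi|=1$.
At the other cusps $\tilde\pi$ takes values in $q^\Z$, hence the value $1$.
So $\tilde\pi$ is the unique trivialization of $\pi^\ast\tau$ over $W_0\sqcup W_1$ that extends the rigidification.
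It follows that \eqref{torsor} holds for $v_0$ if and only if $\eps(x)$ is the jump of $\tilde\pi$ at $x$.
This defines $\eps$.
The uniqueness persists at smaller levels, because every component of the ordinary locus contains a cusp and every annulus above a point of $\Sigma$ is covered by a connected region that joins preimages of its two ends.
The additivity and the $\GL_2(\A_f^p)$-equivariance follow from this description.

The matrix $w=\left(\begin{smallmatrix}0&-1\\p&0\end{smallmatrix}\right)$ normalizes $K_0(p)$ and sends $v_0$ to $1-v_0$.
Thus $w\pi=-\pi$.
Applying $w$ to \eqref{torsor} for $v_0$ shows that $w\eps$ has the defining property of $\eps$.
So $\eps$ is invariant under $w$.
It is invariant under $\GL_2(\Z_p)$ by definition, and hence under $\GL_2(\Q_p)$.
Consequently both sides of \eqref{torsor} are additive and equivariant in $v$.
As $v_0$ generates $\St$, they agree for all $v$.

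It remains to prove (b).
The continuation of $\tilde\pi|_{W_0}$ to the annulus at $x$ is a unit.
Its absolute value is $1$ at the end $|t|=1$, which is attached to $W_0$, and $|q|^{-\eps(x)}$ at the end $|t|=|p|$.
Its dominant monomial therefore has degree $-c\,\eps(x)$.
This degree is the order at $x$ of the reduction of $\tilde\pi|_{W_0}$ (see \cite{BoL}, Section 3).
The inverse of this reduction is the required function.
\end{proof}

\subsection{Igusa trivializations}
Let $\omega$ be the Hodge bundle on $\cX$.
Its pullbacks to the curves $X_K$ form a $\GL_2(\A_f)$-equivariant line bundle on the tower, since isogenies induce isomorphisms on invariant differentials in characteristic zero.
The Hasse invariant $\Ha$ is a section of $\omega^{p-1}$ on $\overline{\cX}$ with divisor $\sum_{x\in\Sigma}x$ (see \cite{KM}, Section 12.4).

Fix a generator $\zeta$ of the Tate module of the formal multiplicative group $\widehat{\mathbb{G}}_m$.
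Let $B$ be a non-cuspidal ordinary point of the tower.
For every non-zero $y\in\mathbf{l}$ there is a unique quasi-isogeny $\widehat{\mathbb{G}}_m\to\widehat{B}$ that sends $\zeta$ to $y$.
Let $\eta_y$ be the invariant differential on $B$ that pulls back to $dT/T$.
Then $\eta_{ty}=t^{-1}\eta_y$ for $t\in\Q_p^\times$.
Hence, for $(\Phi,n)$ as in Section \ref{one}, the element
\begin{equation}\label{value}
\Phi(y)\,\eta_y^{\,n}
\end{equation}
of the fibre of $\omega^n$ is independent of $y$ up to a factor in $1+p^k\Z_p$.
Its formation commutes with isogenies and with the action of $\GL_2(\A_f)$.
We call $\Phi$ \emph{integral} if it maps the primitive vectors of $\Z_p^2$ to units.

\begin{Lem}\label{Igusa}
For small $K_p$ there is a trivialization $s_\Phi$ of $\omega^n$ over $X_K^\od$ whose value at each non-cuspidal point agrees with \eqref{value} up to a factor in $1+p^kO$.
If $\Phi$ is integral, then $s_\Phi$ has norm $1$ at every point, and $s_\Phi^{p-1}$ reduces to $\Ha^n$.
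\end{Lem}
\begin{proof}
Choose $m\geq k$ such that the restriction of $\Phi$ to primitive vectors factors through $(\Z/p^m\Z)^2$.
Let $K_p$ be contained in the principal congruence subgroup of level $p^m$.
Over the ordinary locus of the formal completion of $\cX$, cusps included, the $p^m$-torsion $H$ of the universal formal group is of multiplicative type.
The Igusa covering $\mathfrak{I}=\operatorname{Isom}(\mu_{p^m},H)$ is finite \'etale over this locus, hence affine.
On $\mathfrak{I}$ the differential $dT/T$ defines a generator of $\omega/p^m$ (cf.~\cite{Ka}, Chapter 4).
Lift it to a generator $\eta$ of $\omega$.
Then $\eta^{p-1}$ reduces to $\Ha$, because the Hasse invariant of $(\widehat{\mathbb{G}}_m,dT/T)$ is $1$.

Away from the cusps, the level structure identifies $H$ over $X_K^\od$ with a locally constant cyclic subgroup of $(\Z/p^m\Z)^2$.
Choose a generator $\bar y$ on each connected component.
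Together with $\zeta$ it defines a map to the generic fibre of $\mathfrak{I}$.
This map extends across the cusps because the covering is finite.
The pullback of $\eta$ agrees at each point with $\eta_y$ modulo $p^m$, where $y\in\mathbf{l}$ is any lift of $\bar y$.
We take $s_\Phi=\Phi(\bar y)\eta^n$, for any lift of $\Phi(\bar y)$ to $\Q_p^\times$.
\end{proof}

\begin{Rem}
The line $\mathbf{l}$ is the restriction to the ordinary locus of Scholze's Hodge--Tate period map (cf.~\cite{Sch}).
In that language $(\omega^n,s_\Phi)$ is the pullback of a line bundle on $\PP^1$ with a trivialization along $\PP^1(\Q_p)$.
We do not need this interpretation.
\end{Rem}

\subsection{The main theorem}

\begin{Thm}\label{mainthm}
For every $k\geq1$ there is a $\GL_2(\A_f)$-equivariant homomorphism
$$h\colon\cE\otimes\cP_p\too\Pi(A_k)$$
with the following properties.
\begin{enumerate}[(a)]
\item For $v\in\St$, $a\in\Q_p^\times$ and $\psi\in\cP_p$ we have
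$$h\bigl((a^v,0)\otimes\psi\bigr)=\psi(v)^\ast\alpha_k(\cL_a).$$
\item All values of $c(p-1)\cdot h$ have $p$-power order.
\end{enumerate}
\end{Thm}
\begin{proof}
Let $(\Phi,n)$ and $\psi$ be given, put $\eps=\eps_\psi$ and let $K$ be small.
We consider the rigidified line bundle
$$L(\Phi,n,\psi)=(\omega^n,s_\Phi)^{[\eps]}$$
on $X_K$.
We want to define $h((\Phi,n)\otimes\psi)=\alpha_k(L(\Phi,n,\psi))$.
Let $J$ and $\cJ$ be attached to $(X_K,\cC_K)$ as in Section \ref{Tate}.
Choose a semistable model as in that section that maps to $\cX$.
Let $\fX$ be its formal completion and $\fX^\od$ the preimage of $\overline{\cX}\setminus\Sigma$.
As the special fibre is reduced, the functions on $\fX^\od$ are the functions on $X_K^\od$ that are bounded by $1$.

First, two choices of $s_\Phi$ differ by a function $s\in1+p^k\cO(\fX^\od)$.
The bundle $(\cO,s)^{[\eps]}$ extends to $\fX$, and the extension is trivial modulo $p^k$ as a rigidified bundle.
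So it lies in the kernel of $\cJ(O)\to\cJ(O/p^k)$, on which $\alpha_k$ vanishes.

Next, suppose that $(\Phi,n)=(a^v,0)$.
We may take $s_\Phi=a^{v(\mathbf{l})}$.
Pushing out \eqref{torsor} along $1\mapsto a$ gives
\begin{equation}\label{flat}
L(a^v,0,\psi)=\psi(v)^\ast\cL_a.
\end{equation}
This bundle lies in $J^b$, and it is trivial if $v$ is constant.
Since $\cL_q$ is trivial, we have $\cL_a^{c(p-1)}=\cL_u$ with
$$u=(a^cq^{-\ord_p(a)})^{p-1}\in1+p\Z_p.$$
Thus the $c(p-1)$-th power of \eqref{flat} lies in the kernel of $\cJ(O)\to\cJ(\overline{\F}_p)$.

Now suppose that $\Phi$ is integral.
By Lemma \ref{Igusa} the section $s_\Phi$ generates $\omega^n$ on $\fX^\od$.
So $L(\Phi,n,\psi)$ extends to a rigidified line bundle on $\fX$.
On the special fibre, its $(p-1)$-th power is the pullback of the bundle
$$(\omega^{n(p-1)},\Ha^n)^{[\eps]}=\cO_{\overline{\cX}}\Bigl(n\sum_{x\in\Sigma}\eps(x)\,x\Bigr),$$
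rigidified by the section $1$.
By Proposition \ref{weight} (b), the $c$-th power of this rigidified bundle is trivial.
It follows that $L(\Phi,n,\psi)$ has degree zero on every component of the special fibre, so that it lies in $\cJ(O)$.
It also follows that its $c(p-1)$-th power lies in the kernel of $\cJ(O)\to\cJ(\overline{\F}_p)$.

Every $\Phi$ is the product of an integral function and a function $p^v$ with $v\in C(\PP^1(\Q_p),\Z)$.
Hence $L(\Phi,n,\psi)$ always lies in $J^b$, and $h$ is well defined.
It is independent of $K$ because $\alpha_k$ commutes with pullback.
It is additive in both variables because twisting is.
For $g=(g_p,g^p)\in\GL_2(\A_f)$, the translate of $s_\Phi$ by $g$ is a possible choice of $s_{g_p\Phi}$.
The translate of $\eps_\psi$ is $\eps_{g^p\psi}$ by Proposition \ref{weight} (a).
Therefore $h$ is equivariant.
Property (a) follows from \eqref{flat}.
Property (b) follows from the two computations above and Lemma \ref{alpha}.
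\end{proof}

\section{Periods of elliptic curves}\label{three}
We deduce the arithmetic consequences of Theorem \ref{mainthm}.
Throughout, $\ell$ denotes a prime and
$$H=\HH^1(E_{\overline{\Q}},\Z_\ell)=\Hom(\Lambda_E,\Z_\ell).$$

\subsection{The Galois action}
Theorem \ref{mainthm} involves specific cohomology classes of $E$ that depend on $p$.
The Galois action lets us replace them by the classes that occur in modular symbols.

\begin{Def}
A class $\varphi\in H$ is accessible if every $\Z_\ell$-linear endomorphism of $H$ with image in $\Z_\ell\varphi$ is induced by an element of $\Z_\ell[\cG_\Q]$.
\end{Def}

\begin{Lem}\label{accessible}
\begin{enumerate}[(a)]
\item If $E[\ell]$ is absolutely irreducible, then every class is accessible.
\item If $\ell$ is odd and the subgroup $E(\R)[\ell]\subseteq E[\ell]$ is not Galois stable, then every class fixed by complex conjugation is accessible.
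\end{enumerate}
\end{Lem}
\begin{proof}
Part (a) follows from Burnside's theorem and Nakayama's lemma.
For (b) decompose $H=H^+\oplus H^-$ under complex conjugation.
Both summands have rank one, and both projections come from $\Z_\ell[\cG_\Q]$.
The line $H^-/\ell$ is the annihilator of $E(\R)[\ell]$, so it is not Galois stable.
Hence some element of $\cG_\Q$ has a component $H^-\to H^+$ that is an isomorphism.
This component and the projection to $H^+$ span $\Hom(H,H^+)$.
\end{proof}

Let $p$ be a prime of split multiplicative reduction, $\varphi\in H$ and $A$ an $\ell$-primary torsion group.
We say that a homomorphism $\lambda\colon D_p\to A$ is \emph{$\varphi$-split} if the map
$$\St_p\otimes D_p\otimes\cP_p\too\Pi(A),\qquad v\otimes a\otimes\psi\longmapsto\psi(v)^\ast(\varphi\otimes\lambda(a))$$
extends to a $\GL_2(\A_f)$-equivariant homomorphism on $\cE_p\otimes\cP_p$.

\begin{Pro}\label{split}
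Let $\varphi$ be accessible.
\begin{enumerate}[(a)]
\item An element of the pro-$\ell$ completion of $\Q_p^\times$ that is killed by all $\varphi$-split homomorphisms, for all $k$, lies in $q_p^{\Z_\ell}$.
\item If $\ell\neq p$, then the homomorphism
$$\lambda_p\colon D_p\too(\F_p^\times)_\ell,\qquad a\longmapsto\bigl(a^{c_p}q_p^{-\ord_p(a)}\bmod p\bigr)_\ell$$
is $\varphi$-split.
\end{enumerate}
\end{Pro}
\begin{proof}
Let $h_\ell$ be the $\ell$-primary component of the map of Theorem \ref{mainthm}.
For $\gamma\in\Hom_{\Z_\ell}(H,\Z_\ell)$ choose $\sigma_\gamma\in\Z_\ell[\cG_\Q]$ that acts on $H$ by $x\mapsto\gamma(x)\varphi$.
The map $\sigma_\gamma\circ h_\ell$ is again $\GL_2(\A_f)$-equivariant.
As the morphisms $\psi(v)$ are defined over $\Q$, it sends $(a^v,0)\otimes\psi$ to
$$\psi(v)^\ast\bigl(\varphi\otimes\gamma(\alpha_k(\cL_a)_\ell)\bigr).$$
So the homomorphisms $a\mapsto\gamma(\alpha_k(\cL_a)_\ell)$ are $\varphi$-split.
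By Lemma \ref{tatecurve}, the maps $a\mapsto\alpha_k(\cL_a)$ are continuous and jointly injective on the profinite group $\Q_p^\times/q_p^\Z$.
Their $\ell$-primary components are therefore jointly injective on its pro-$\ell$ part.
This proves (a).

Let $\ell\neq p$.
By Theorem \ref{mainthm} (b) the map $c_ph_\ell$ is killed by $p-1$.
Since $\Pi$ is exact, it takes values in $\Pi((\F_p^\times)_\ell)$.
As $\cL_{q_p}$ is trivial, Lemma \ref{tatecurve} (a) gives
$$c_p\cdot\alpha_k(\cL_a)_\ell=\hat\tau\otimes\lambda_p(a).$$
Choose $\gamma$ with $\gamma(\hat\tau)=1$.
Then $\sigma_\gamma\circ c_ph_\ell$ is the extension required in (b).
\end{proof}

\subsection{Modular symbols}\label{symbols}
Let $S$ be a non-empty set of primes of split multiplicative reduction.
Let $\pi\colon X_0(N)\to E$ be a non-constant morphism over $\Q$ that sends all cusps to $0$.
Then $\pi^\ast\omega_E$ is a multiple of $f$, and the local component of the automorphic representation of $f$ at each $p\in S$ is the Steinberg representation.
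The $\Z[\GL_2(\Q_S)]$-module generated by $\pi$ is thus isomorphic to the one generated by an Iwahori-fixed vector of $\St_S\otimes\C$.
In other words, there is a $\GL_2(\Q_S)$-equivariant map
$$\psi\colon\St_S\too\cP\qquad\mbox{with}\qquad\psi(1_{\Z_S})=\pi.$$
Its image is fixed by the component of $K_0(N)$ outside $S$.

We have $Y_K(\C)=\GL_2(\Q)^+\backslash(\mathcal{H}\times\GL_2(\A_f)/K)$, where $\mathcal{H}$ is the upper half plane.
Let $\Delta_0$ be the group of divisors of degree zero on $\PP^1(\Q)$.
Evaluating cohomology classes on paths between cusps in $\mathcal{H}\times\{1\}$ gives a pairing
$$\ev\colon\Pi(A)\otimes\Delta_0\too A.$$
It is invariant under $\GL_2(\Q)^+$, which acts on $\Pi(A)$ through its diagonal embedding into $\GL_2(\A_f)$.
We use the same notation for coefficients in $\Z$ and $\Z_\ell$.

\subsection{Darmon's periods}
Take $S=\{p\}$ and let $\Gamma\subseteq\SL_2(\Z[1/p])$ be the group of matrices that are upper triangular modulo $N/p$.
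For $\varphi\in\Hom(\Lambda_E,\Z)$ the homomorphism
$$\mu_\varphi\colon\St_p\otimes\Delta_0\too\Z,\qquad v\otimes d\longmapsto\ev(\psi(v)^\ast\varphi\otimes d)$$
is $\Gamma$-invariant.
Thus every $\xi\in\HH_1(\Gamma,\Delta_0)$ has a period
$$I_\varphi(\xi)=\mu_\varphi(z_p\cap\xi)\in\varprojlim_kD_p=\Q_p^\times.$$

These include the periods of \cite{Da}.
Indeed, for $z\in\C_p\setminus\Q_p$ the function $\Phi_z(y_1,y_2)=y_1-zy_2$ is homogeneous of degree one, and $\gamma\Phi_z/\Phi_z$ is a constant multiple of $t\mapsto(t-\gamma z)/(t-z)$.
So this cocycle represents $z_p$ after extending coefficients to $\C_p^\times$ (cf.~\cite{BG2}, Lemma 6.8, and \cite{Ge}, Section 2.3).
Let $\pi$ be the Weil parametrization and let $\varphi$ be the real part, scaled to map $\Lambda_E$ onto $\Z$.
Then $\mu_\varphi$ is Darmon's system of measures.
His period $I_\Psi$ is, up to inversion, $I_\varphi(\gamma\otimes([y]-[x]))$, where $\gamma\in\Gamma$ generates the split torus given by $\Psi$ and $x,y$ are its fixed cusps.

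\begin{Thm}\label{Darmon}
Suppose that $E$ is the only curve in its $\Q$-isogeny class and that its discriminant is not a square.
Let $\pi\colon X_0(N)\to E$ be a modular parametrization with $\pi(\infty)=0$.
Then $\pi$ sends all cusps to $0$, and
$$I_\varphi(\xi)\in q_p^\Z$$
for all $\varphi\in\Hom(\Lambda_E,\Z)$ and $\xi\in\HH_1(\Gamma,\Delta_0)$.
In particular, Conjecture 3 of \cite{Da} holds for $E$.
\end{Thm}
\begin{proof}
The Galois module $E[\ell]$ is irreducible for all $\ell$.
It is even absolutely irreducible.
For odd $\ell$ this is because complex conjugation has distinct rational eigenvalues, and for $\ell=2$ it is because the discriminant is not a square.
The images of the cusps generate a subgroup that is finite by the theorem of Manin and Drinfeld, and on which $\cG_\Q$ acts through an abelian quotient.
So this subgroup is trivial.

By Lemma \ref{accessible} the class $\varphi$ is accessible for every $\ell$.
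Let $\lambda\colon D_p\to A$ be $\varphi$-split.
Evaluate the corresponding extension at $\psi$ and compose with $\ev$.
As $\psi$ is fixed by the image of $\Gamma$ in $\GL_2(\A_f^p)$, this gives a $\Gamma$-invariant map $\cE_p\otimes\Delta_0\to A$ that extends $\lambda\otimes\mu_\varphi$.
By Lemma \ref{vanish} we have $\lambda(I_\varphi(\xi))=0$.
By Proposition \ref{split} (a) the image of $I_\varphi(\xi)$ in the profinite group $\Q_p^\times/q_p^\Z$ has trivial pro-$\ell$ component for every $\ell$.
\end{proof}

\subsection{The conjecture of Mazur and Tate}
Let $M>2$ be an integer whose set $S$ of prime divisors consists of $r$ primes of split multiplicative reduction.
Fix $p_0\in S$, with $p_0=\ell$ if $\ell\in S$, and put
$$c'=\prod_{p\in S\setminus\{p_0\}}c_p,\qquad Q=\prod_{p\in S}\bigl([\rec_p(q_p)]-1\bigr)\in I^r,$$
where $I$ is the augmentation ideal of $\Z_\ell[G_M]$.
We first prove a twisted form of the congruence. The twist is needed for $\ell=2$.

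\begin{Pro}\label{twisted}
Assume that $\{x\}\in\Z_{(\ell)}\Lambda_E$ for all $x\in\Q$, and let $\varphi\in H$ be accessible.
Let $d$ be prime to $M$, and let $T\subseteq\frac1d\Z/\Z$ be stable under multiplication by all $p\in S$.
Then $\nu=c_{p_0}^{-1}\sum_{t\in T}\varphi(\{t\})$ lies in $\Z_\ell$, the element
$$\Theta_T=\sum_{a\in(\Z/M\Z)^\times}\ \sum_{t\in T}\varphi(\{a/M+t\})\,[a]$$
lies in $I^r$, and
$$c'\,\Theta_T\equiv\nu\,Q\quad\bmod I^{r+1}.$$
\end{Pro}
\begin{proof}
There is an integer $m$ prime to $\ell$ with $m\{x\}\in\Lambda_E$ for all $x$.
The map $z\mapsto2\pi im\int_{i\infty}^zf$ defines a morphism $\pi\colon X_0(N)\to E$ that sends all cusps to $0$.
It is defined over $\Q$, because it is determined by the rational differential $\pi^\ast\omega_E$ and its value at $\infty$.
Let $\psi$ be as in Section \ref{symbols}.
For $t\in\frac1d\Z$ let $n_t$ be the component outside $S$ of the matrix $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$, and put
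$$\psi_T=\sum_{t\in T}n_{-t}\,\psi\colon\St_S\too\cP.$$
This map is $\GL_2(\Q_S)$-equivariant.
Its image is fixed by the component outside $S$ of $\diag(u,1)$ for all $u\in U$.
Since $\diag(u,1)$ fixes the cusps $0$ and $\infty$, the homomorphism
$$\mu\colon\St_S\too\Z_\ell,\qquad v\longmapsto m^{-1}\ev\bigl(\psi_T(v)^\ast\varphi\otimes([0]-[\infty])\bigr)$$
is $U$-invariant.

Let $a\in\Z$ and $t,t'\in\frac1d\Z$ with $Mt'\equiv t\bmod\Z$.
Comparing components inside and outside $S$, we see that $n_{-t}\psi(1_{a+M\Z_S})$ is the translate of $\pi$ by the global matrix $\left(\begin{smallmatrix}M&a-Mt'\\0&1\end{smallmatrix}\right)$.
On $\mathcal{H}\times\{1\}$ this translate is $z\mapsto\pi((z-a)/M+t')$.
As $t$ runs through $T$, so does $t'$.
Hence
$$\mu(a+M\Z_S)=\sum_{t\in T}\varphi(\{-a/M+t\}),\qquad\mbox{and likewise}\qquad\mu(\Z_S)=\sum_{t\in T}\varphi(\{t\}).$$
Since $[a]=[-a]$ in $G_M$, we have $\Theta(\mu)=\Theta_T$.

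Fix $p\in S$ and put $W=\bigotimes_{p'\neq p}\St_{p'}$.
We may view $\psi_T$ as a map $W\to\cP_p$.
Let $\lambda\colon D_p\to A$ be $\varphi$-split.
Composing the corresponding extension with this map and with $m^{-1}\ev(\,\cdot\otimes([0]-[\infty]))$ gives a $U$-invariant map $\cE_p\otimes W\to A$ that extends $\lambda\otimes\mu$.
By Lemma \ref{vanish} the image of $z_p$ in $\HH^1(U,\Hom(W,A))$ vanishes.
Taking the cup product with the remaining classes $z_{p'}$, we conclude that
\begin{equation}\label{kill}
\mbox{applying $\lambda$ to the factor $D_p$ annihilates $\per(\mu)$.}
\end{equation}

Let $p\neq p_0$, so that $p\neq\ell$.
On $\Z_\ell\otimes D_p$, multiplication by $c_p$ is the sum of $\lambda_p$ and the map $a\mapsto q_p^{\ord_p(a)}$.
By \eqref{kill} and Proposition \ref{split} (b), the first summand annihilates $\per(\mu)$.
Applying this for every $p\neq p_0$ gives
$$c'\per(\mu)=P\otimes\bigotimes_{p\neq p_0}q_p,$$
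where $P\in\Z_\ell\otimes D_{p_0}$ is obtained from $\per(\mu)$ by applying $\ord_p$ to all factors with $p\neq p_0$.
As $k$ varies, $P$ defines an element of the pro-$\ell$ completion of $\Q_{p_0}^\times$.
By \eqref{kill} it is killed by all $\varphi$-split homomorphisms.
So Proposition \ref{split} (a) shows that $P=q_{p_0}^{n}$ for some $n\in\Z_\ell$.
Proposition \ref{leading} (a) gives $nc_{p_0}=\mu(\Z_S)$, that is, $n=\nu$.
Thus
$$c'\per(\mu)=\nu\cdot q_{p_1}\otimes\cdots\otimes q_{p_r},$$
and the claim follows from Proposition \ref{leading} (b).
\end{proof}

\begin{Def}\label{admissible}
The prime $\ell$ is admissible for $E$ if the following two conditions hold.
\begin{enumerate}[(i)]
\item We have $\{x\}\in\Z_{(\ell)}\Lambda_E$ for all $x\in\Q$.
\item If $\ell$ is odd, then $E(\R)[\ell]$ is not Galois stable. If $\ell=2$, then $\cG_\Q\to\Aut(E[2])$ is onto.
\end{enumerate}
\end{Def}

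We will use the theorem of \v{C}esnavi\v{c}ius that the Manin constant of an optimal elliptic curve of conductor $N$ is prime to $\ell$ whenever $\ell^2\nmid N$ (see \cite{Ce}).

\begin{Lem}\label{criteria}
The prime $\ell$ is admissible in each of the following cases.
\begin{enumerate}[(a)]
\item The module $E[\ell]$ is absolutely irreducible, and $\ell$ does not divide the Manin constant of the optimal curve isogenous to $E$.
\item The curve $E$ is semistable, and $\ell$ does not divide $|E(\Q)_\tors|$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\pi_0\colon X_0(N)\to E_0$ be the optimal parametrization and $\delta\colon E_0\to E$ a cyclic isogeny over $\Q$.
Write $\delta^\ast\omega_E=c_\delta\,\omega_{E_0}$.
The integer $c_\delta$ divides $\deg\delta$.
In both cases the Manin constant of $E_0$ is prime to $\ell$.
So condition (i) holds as soon as $\ell\nmid c_\delta$ and the images of the cusps under $\delta\circ\pi_0$ have order prime to $\ell$.

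In case (a) the degree of $\delta$ is prime to $\ell$.
The subgroup generated by the images of the cusps has abelian Galois action, so it has no $\ell$-torsion.
Condition (ii) is clear.

In case (b) all cusps are rational, so their images have order prime to $\ell$.
Suppose that $\ell=2$.
Then $E[2]$ is irreducible, so $\deg\delta$ is odd.
If $\Q(E[2])$ were a cyclic cubic field, it would be unramified outside $2$, because inertia groups at odd primes act unipotently.
No such field exists, and (ii) follows.

Suppose that $\ell$ is odd.
By semistability, every Galois stable subgroup of order $\ell$ of $E$ is isomorphic to $\Z/\ell\Z$ or to $\mu_\ell$ (see \cite{Se}, Section 5.4).
The first possibility is excluded by our assumption, and $\mu_\ell$ is not contained in $E(\R)$.
This proves (ii).
It remains to show that $\ell\nmid c_\delta$ when $\ell$ divides $\deg\delta$.
The kernel of the dual isogeny is cyclic and contains $\mu_\ell$.
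By duality, $\ker\delta$ contains a rational point of order $\ell$.
This point does not lie in the formal group of $E_0$ over $\Z_\ell$, whose group of $\ell\Z_\ell$-valued points is torsion-free.
So the cyclic group $\ker\delta$ meets the formal group trivially.
The formal groups have finite height, and Weierstrass preparation shows that $\delta$ induces an isomorphism between them.
Hence $c_\delta$ is an $\ell$-adic unit.
\end{proof}

\begin{Thm}\label{MT}
Let $\ell$ be admissible for $E$.
Then $\theta_1/c_{p_0}\in\Z_\ell$ and $\theta_M\in I^r$, and we have
$$c'\,\theta_M\equiv\frac{\theta_1}{c_{p_0}}\prod_{p\in S}\bigl([\rec_p(q_p)]-1\bigr)\quad\bmod I^{r+1}.$$
In particular, the $\ell$-part of \eqref{conj} holds whenever $\ell\nmid c'$.
\end{Thm}
\begin{proof}
If $\ell$ is odd, the class $\varphi=\re/\Omega$ lies in $H$ and is accessible by Lemma \ref{accessible}.
The claim is then Proposition \ref{twisted} for $T=\{0\}$.

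Let $\ell=2$.
Then every class is accessible.
Recall that $\{-x\}$ is the complex conjugate of $\{x\}$.

Suppose first that the discriminant of $E$ is negative.
Then $\Omega$ is a primitive vector of $\Lambda_E$, and we choose $\varphi\in\Hom(\Lambda_E,\Z)$ with $\varphi(\Omega)=1$.
We have
$$\varphi(\{x\})+\varphi(\{-x\})=2\re\{x\}/\Omega.$$
For $T=\{0\}$ this gives $\Theta_T=\theta_M$ and $\varphi(\{0\})=\theta_1$.
So the claim follows from Proposition \ref{twisted} again.

Suppose now that the discriminant is positive.
Then $\varphi=2\re/\Omega$ is integral on $\Lambda_E$, and
$$\theta_M=\frac12\sum_a\varphi(\{a/M\})\,[a]$$
lies in $\Z_2[G_M]$, because the terms for $a$ and $-a$ agree.
The field $\Q(E[2])$ is totally real with Galois group $S_3$.
Its intersection with $F=\Q(\sqrt{-1},\sqrt{p}:p\in S)$ is a real field of degree at most two.
By Chebotarev's theorem there is a prime $\rho\nmid N$ whose Frobenius has order $3$ on $\Q(E[2])$ and acts as complex conjugation on $F$.
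Then the Hecke eigenvalue $a_\rho$ is odd, $\rho\equiv3\bmod4$, and every $p\in S$ is a square modulo $\rho$.

Let $T$ be the set of $b/\rho$, where $b$ runs through the non-zero squares modulo $\rho$.
It is stable under multiplication by $S$, and the non-zero elements of $\frac1\rho\Z/\Z$ form the disjoint union of $T$ and $-T$.
The Hecke relation
$$\sum_{b=1}^{\rho-1}\{x+b/\rho\}=a_\rho\{\rho x\}-\{\rho^2x\}-\{x\}$$
and the symmetry $\varphi(\{-x\})=\varphi(\{x\})$ give
$$\Theta_T=\bigl(a_\rho[\rho]^{-1}-[\rho]^{-2}-1\bigr)\,\theta_M\qquad\mbox{and}\qquad\sum_{t\in T}\varphi(\{t\})=(a_\rho-2)\,\theta_1.$$
The factor in front of $\theta_M$ has augmentation $a_\rho-2\in\Z_2^\times$.
So it is a unit modulo $I^{r+1}$, and it acts on $I^r/I^{r+1}$ as $a_\rho-2$.
Dividing the congruence of Proposition \ref{twisted} by this unit completes the proof.
\end{proof}

\begin{Cor}\label{semistable}
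Let $E$ be semistable and let $R\subseteq\Q$ be a subring in which $|E(\Q)_\tors|$ is invertible.
If $r>1$, assume in addition that $c_p\in R^\times$ for all $p\in S$.
Then $\theta_1/\prod_{p\in S}c_p$ lies in $R$, the element $\theta_M$ lies in the $r$-th power of the augmentation ideal of $R[G_M]$, and the congruence \eqref{conj} holds.
\end{Cor}
\begin{proof}
All three assertions can be checked over $\Z_\ell$ for the primes $\ell\notin R^\times$.
Such a prime is admissible by Lemma \ref{criteria} (b), and it does not divide $c'$.
Hence Theorem \ref{MT} applies.
\end{proof}

\begin{Rem}\label{open}
Chi, Liu and Nie have announced a proof of Manin's conjecture for all optimal curves (see \cite{CLN}).
We have not used it.
It removes the condition on the Manin constant from Lemma \ref{criteria} (a).

The divisibility of $\theta_1$ by $c_{p_0}$ in Theorem \ref{MT} is predicted by the conjecture of Birch and Swinnerton-Dyer, and it is closely related to Ribet's level lowering theorem (cf.~\cite{Ri}).
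Our argument divides by one Tamagawa number only.
If $r>1$ and $\ell$ divides $c'$ for every permitted choice of $p_0$, we therefore obtain \eqref{conj} only after multiplication by $c'$.

We also make no claim about primes that are not admissible.
Such primes need not divide $|E(\Q)_\tors|$ when $E$ is not semistable.
Examples are odd primes $\ell$ for which $E(\R)[\ell]$ is Galois stable with non-trivial action, and the prime $2$ when $\Q(E[2])$ is a cyclic cubic field.
The latter case is also the reason for the hypothesis on the discriminant in Theorem \ref{Darmon}.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{BL} D.~Barrera Salazar and J.-P.~Llerena-C\'ordova, \emph{On periods of elliptic curves}, arXiv:2606.02254.
\bibitem{BG1} F.~Bergunde and L.~Gehrmann, \emph{On the order of vanishing of Stickelberger elements of Hilbert modular forms}, Proc. Lond. Math. Soc. 114 (2017).
\bibitem{BG2} F.~Bergunde and L.~Gehrmann, \emph{Leading terms of anticyclotomic Stickelberger elements and $p$-adic periods}, Trans. Amer. Math. Soc. 370 (2018).
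\bibitem{BoL} S.~Bosch and W.~L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties I}, Math. Ann. 270 (1985).
\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem{Br} C.~Breuil, \emph{S\'erie sp\'eciale $p$-adique et cohomologie \'etale compl\'et\'ee}, Ast\'erisque 331 (2010).
\bibitem{BH} D.~Bullach and M.~Honnor, \emph{On the refined `Birch--Swinnerton-Dyer type' conjectures of Mazur and Tate}, arXiv:2511.07203.
\bibitem{Ce} K.~\v{C}esnavi\v{c}ius, \emph{The Manin constant in the semistable case}, Compos. Math. 154 (2018).
\bibitem{CLN} Z.~Chi, S.~Liu and P.~Nie, \emph{On the Manin constant}, arXiv:2610.25672.
\bibitem{Da} H.~Darmon, \emph{Integration on $\mathcal{H}_p\times\mathcal{H}$ and arithmetic applications}, Ann. of Math. 154 (2001).
\bibitem{DS} S.~Dasgupta and M.~Spie\ss, \emph{Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units}, J. Eur. Math. Soc. 20 (2018).
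\bibitem{DR} P.~Deligne and M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349, Springer, 1973.
\bibitem{DW} C.~Deninger and A.~Werner, \emph{Line bundles and $p$-adic characters}, Progr. Math. 239, Birkh\"auser, 2005.
\bibitem{dS} E.~de Shalit, \emph{$p$-adic periods and modular symbols of elliptic curves of prime conductor}, Invent. Math. 121 (1995).
\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{Ge} L.~Gehrmann, \emph{Invertible analytic functions on Drinfeld symmetric spaces and universal extensions of Steinberg representations}, arXiv preprint, 2020.
\bibitem{GS} R.~Greenberg and G.~Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).
\bibitem{Ka} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973.
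\bibitem{KM} N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.
\bibitem{Le} E.~Lecouturier, \emph{On the Mazur--Tate conjecture for prime conductor and Mazur's Eisenstein ideal}, arXiv:1910.03792.
\bibitem{Ll} J.-P.~Llerena-C\'ordova, \emph{Numerical study of refined conjectures of the BSD type}, arXiv:2412.17703.
\bibitem{MT} B.~Mazur and J.~Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).
\bibitem{Ri} K.~Ribet, \emph{On modular representations of $\operatorname{Gal}(\overline{\Q}/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).
\bibitem{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{Se} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
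\bibitem{Ta} J.~Tate, \emph{$p$-divisible groups}, Proceedings of a conference on local fields, Springer, 1967.
\end{thebibliography}

\end{document}
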